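# Riesz transforms from semigroup gradient bounds: Meyer's inequality without the chain rule, and manifolds without doubling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Meyer's equivalence $\|\sqrt{\Gamma(f)}\|_p\asymp\|A^{1/2}f\|_p$, $2\le p<\infty$, for every symmetric Markov semigroup $e^{-tA}$ that has a carré du champ and satisfies the Bakry–Émery gradient bound. No diffusion property is assumed. In particular, on graphs satisfying $CD(0,\infty)$ the Riesz transform has norm at most $Cp$, with $C$ absolute. The range of $p$ and the order of growth are both optimal. We also prove that on an arbitrary Riemannian manifold the single estimate $\|\nabla e^{t\Delta}\|_{\infty\to\infty}\lesssim t^{-1/2}$ implies that the Riesz transform is bounded for all $2\le p<\infty$.

## 1. Introduction

### 1.1 Setting

Let $(X,m)$ be a $\sigma$-finite measure space. All functions are real. Let $P_t=e^{-tA}$ be a strongly continuous self-adjoint semigroup on $L^2$, given by sub-probability kernels $p_t(x,dy)$. Put
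$$\mathcal F=D(A^{1/2}),\qquad \mathcal E(u,w)=\langle A^{1/2}u,A^{1/2}w\rangle,\qquad \mathcal E(u)=\mathcal E(u,u).$$
We assume throughout that for every $u\in\mathcal F$ the *carré du champ* exists as a limit in $L^1$:
$$\Gamma(u)=\lim_{t\downarrow0}\Gamma_t(u),\qquad \Gamma_t(u)(x)=\frac1{2t}\int (u(y)-u(x))^2\,p_t(x,dy).$$
Then $\int\Gamma(u)\le\mathcal E(u)$. We say there is *no killing* if equality always holds. Replacing $A$ by $A+\kappa$, $\kappa\ge0$, changes neither $\mathcal F$ nor $\Gamma$.

Section 2.1 checks that this setting includes conservative semigroups with a carré du champ in the classical sense. It also includes weighted manifolds, where $\Gamma(u)=|\nabla u|^2$, and locally finite weighted graphs, where
$$\Delta u(x)=\frac1{m(x)}\sum_y\omega_{xy}(u(y)-u(x)),\qquad \Gamma(u)(x)=\frac1{2m(x)}\sum_y\omega_{xy}(u(y)-u(x))^2 .$$
On manifolds and graphs, $-\Delta$ denotes the Friedrichs extension.

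### 1.2 The problem and the best previous results

P.-A. Meyer's problem (see the introduction of [JM]) asks when $\|\sqrt{\Gamma(f)}\|_p$ and $\|A^{1/2}f\|_p$ are comparable. The upper estimate
$$\|\sqrt{\Gamma(f)}\|_p\le C_p\|A^{1/2}f\|_p\qquad(f\in\mathcal F)\tag{$R_p$}$$
is the boundedness of the Riesz transform. The natural hypothesis is the gradient bound
$$\Gamma(P_tf)\le b^2P_t\Gamma(f)\qquad(f\in\mathcal F,\ t>0),\tag{$BE_b$}$$
with $b\ge1$. For $b=1$ this is the semigroup form of the condition $\Gamma_2\ge0$, also written $CD(0,\infty)$.

**Diffusions.**

- Bakry [Ba1, Ba2] solved the problem for diffusions with $\Gamma_2\ge0$.
- Auscher, Coulhon, Duong and Hofmann [ACDH, Theorem 1.3] derived $(R_p)$ for $2<p<p_0$ from $\|\nabla P_t\|_{p_0\to p_0}\lesssim t^{-1/2}$, assuming volume doubling and a Poincaré inequality. Their Theorem 1.4 treats $p_0=\infty$, assuming doubling and pointwise bounds on the heat kernel and its gradient.
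- Chen, Duong, Li and Yan [CDLY] recently proved $(R_p)$ for $2<p<\infty$ on complete manifolds satisfying $(BE_b)$. This was conjectured in [CD].
- For $1<p<2$, no hypothesis is needed on complete manifolds [CJLL].

**Semigroups that are not diffusions.**

- Junge and Mei [JM] proved the *lower* estimate $\|A^{1/2}f\|_p\lesssim\|\sqrt{\Gamma(f)}\|_p$ for $p\ge2$, under $\Gamma_2\ge0$ and regularity assumptions.
- Dimension-free *upper* estimates were known in settings with a group or similar algebraic structure. These include the discrete cube and abelian groups [LP1, LP2, DIPV], and Fourier multiplier semigroups [JMP].
- The graph version of [ACDH] in [BR] requires doubling and Poincaré inequalities. These were recently proved for $CD(0,\infty)$ graphs of bounded degree [VD], but the constants necessarily depend on the degree.

To my knowledge, it was open whether $\Gamma_2\ge0$ alone implies $(R_p)$ for any $p>2$. This includes the case of finite graphs, with a constant independent of the graph.

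### 1.3 New results

The letter $C$ denotes absolute constants.

**Theorem A.** *Assume $(BE_b)$. Then $(R_p)$ holds for $2\le p<\infty$, with a constant depending only on $p$ and $b$. If $b=1$, then*
$$\|\sqrt{\Gamma(f)}\|_p\le Cp\,\|A^{1/2}f\|_p\qquad(f\in\mathcal F).$$

On the discrete cubes there is no dimension-free bound for $1<p<2$ (Lamberton's example), and the order $p$ is attained; see [DIPV, §1.3]. So the theorem is optimal in both respects.

For the second theorem, put $R_s=(1+s^2A)^{-1}$ and consider the condition
$$\|\sqrt{\Gamma(R_sk)}\|_\infty\le \frac Bs\|k\|_\infty\qquad(k\in L^2\cap L^\infty,\ s>0),\tag{$G$}$$
with $B\ge1$. Since $R_s=\int_0^\infty e^{-r}P_{rs^2}\,dr$, it follows from $\|\sqrt{\Gamma(P_tk)}\|_\infty\lesssim t^{-1/2}\|k\|_\infty$.

**Theorem B.** *Let $X$ be any weighted Riemannian manifold, and let $A=-\Delta+\kappa$ with $\kappa\ge0$. If $(G)$ holds, then $(R_p)$ holds for $2\le p<\infty$, with a constant depending only on $p$ and $B$.*

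This is the case $p_0=\infty$ of the criterion of [ACDH], with all geometric assumptions removed. We do not treat finite $p_0$.

Theorem B contains the theorem of [CDLY], because $(BE_b)$ implies $(G)$ by Lemma 1. The converse implication is false, as the following example shows.

**Example.** Take $\mathbb R$ with the increasing density $\rho=e^{x^3}$. Let $u=R_sk$ with $|k|\le1$, so that $|u|\le1$ and $|Au|\le2/s^2$. For each $x$, some $y\in[x-s,x]$ has $|u'(y)|\le2/s$. Integrating $(\rho u')'=-\rho Au$ from $y$ to $x$ gives $|u'(x)|\le4/s$, so $(G)$ holds. On the other hand, $(BE_b)$ would force $P_t1=1$ by the cutoff argument of [HL, Theorem 1.2], while the diffusion with drift $3x^2$ explodes.

We also prove the lower estimate in the same generality. It needs no curvature assumption.

**Proposition C.** *If there is no killing, then $\|A^{1/2}f\|_p\le4p\,\|\sqrt{\Gamma(f)}\|_p$ for $2\le p<\infty$ and $f\in\mathcal F$.*

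Following Hua and Lin [HL], call a graph *complete* if there are finitely supported functions $\eta_k\uparrow1$ with $\Gamma(\eta_k)\le1/k$. If the graph is complete and $\inf m>0$, then $CD(-\kappa,\infty)$ is equivalent to
$$\Gamma(P_tf)\le e^{2\kappa t}P_t\Gamma(f)\qquad(f\in\mathcal F)$$
by [HL, Theorem 4.1]. For bounded Laplacians this is in [LL]. The inequality says that $e^{-2\kappa t}P_t$ satisfies $(BE_1)$, so we obtain the following.

**Corollary D.** *Let a locally finite weighted graph satisfy $CD(-\kappa,\infty)$, $\kappa\ge0$. Suppose that its Laplacian is bounded, or that it is complete with $\inf m>0$. Then for $2\le p<\infty$ and $f\in\mathcal F$,*
$$\frac1{4p}\|(-\Delta)^{1/2}f\|_p\le\|\sqrt{\Gamma(f)}\|_p\le Cp\,\|(2\kappa-\Delta)^{1/2}f\|_p .$$

With $\kappa=0$ this applies, uniformly in the size, to slices of the cube and to symmetric groups generated by all transpositions. These satisfy $CD(0,\infty)$ by [KKRT].

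### 1.4 Method

Hua and Lin showed that the gradient-bound method survives the loss of the chain rule. Their tools are cutoff functions with small gradient and a Caccioppoli inequality proved by symmetrization. Our proofs use tools of a similar kind. Our Caccioppoli inequality (Lemma 5) uses only bounds on $u$ and $A^{1/2}u$. Our cutoffs (Lemma 6) live at all scales at once and replace a Whitney covering.

Splitting $f$ into a smooth and a rough part at a stopping scale comes from [ACDH], and is also used in [CDLY]. Proposition C adapts the Brezis–Strauss decomposition [BS]. Decompositions of that kind were applied to Riesz transforms in [OSS, CJLL], and on complete manifolds the lower estimate already follows from [CJLL] by duality.

## 2. Preliminaries and reductions

### 2.1 Standard facts

For $u,w\in L^2$ let $\mathcal E_t(u,w)=t^{-1}\langle u-P_tu,w\rangle$. By symmetry,
$$\mathcal E_t(u,w)=\frac1{2t}\iint(u(y)-u(x))(w(y)-w(x))\,p_t(x,dy)\,m(dx)+\frac1t\int uw\,(1-P_t1).\tag{1}$$
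By the spectral theorem, $\mathcal E_t(u)\uparrow\mathcal E(u)$ as $t\downarrow0$, and the limit is infinite if $u\notin\mathcal F$. This has three consequences.

- The map $u\mapsto\sqrt{\Gamma(u)}$ is pointwise sublinear, and $\|\sqrt{\Gamma(u)}-\sqrt{\Gamma(w)}\|_2^2\le\mathcal E(u-w)$. The same holds for $\Gamma_t$.
- $\mathcal F_b=\mathcal F\cap L^\infty$ is an algebra.
- *Contraction principle.* Let $(w_j)$ and $(u_i)$ be countable families in $L^2$. Suppose that $\sum w_j^2\le\sum u_i^2$, and that $\sum(w_j(x)-w_j(y))^2\le\sum(u_i(x)-u_i(y))^2$ for all $x,y$. Then $\sum\mathcal E(w_j)\le\sum\mathcal E(u_i)$.

Let $\mathbb D=\{2^k:k\in\mathbb Z\}$. Sums and suprema over $s$ always run over $\mathbb D$. For $0\le h\in L^2$,
$$\Big\|\sup_sR_sh\Big\|_2^2+\sum_ss^2\mathcal E(R_sh)\le C\|h\|_2^2.\tag{2}$$
The first term is bounded by the maximal ergodic theorem [DS, VIII.7], since $R_s$ is an average of the means $T^{-1}\int_0^TP_t\,dt$. The second is bounded by the spectral theorem.

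We now check that $\Gamma$ exists, without killing, in the three examples. We have
$$2t\,\Gamma_t(u)=(P_t-I)(u^2)+2u(u-P_tu)-u^2(1-P_t1).\tag{3}$$
If $P_t1=1$, $u\in D(A)$, and $u^2$ lies in the domain of the $L^1$ generator, then (3) gives $\Gamma(u)=uAu-\frac12A(u^2)$. The same holds for $u\in C_c^\infty$ on a manifold, because the last term of (3) has $L^1$ norm $\int(I-P_t)(u^2)=o(t)$. In both cases the convergence extends to $\mathcal F$ by density.

On a graph, $p_t(x,\{y\})/t\to\omega_{xy}/m(x)$ for $y\ne x$. Hence $\liminf\Gamma_t(u)\ge\Gamma(u)$ pointwise. Since $\int\Gamma_t(u)\le\mathcal E(u)=\int\Gamma(u)$, the convergence holds in $L^1$.

**Lemma 1.** *$(BE_b)$ implies $\Gamma(R_sf)\le b^2R_s\Gamma(f)$ for $f\in\mathcal F$. It also implies $(G)$ with $B=4b$.*

*Proof.* The first claim follows from sublinearity and Cauchy–Schwarz, since $R_s$ is an average of the $P_t$.

Let $k\in L^2$ with $|k|\le1$, and put $w=R_sk$. Then $|w|\le1$ and $|w-P_tw|\le t\|Aw\|_\infty\le2t/s^2$. Also
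$$R_s(P_t-I)(w^2)=s^{-2}\int_0^tP_r(R_s-I)(w^2)\,dr\le t/s^2 .$$
Apply $R_s$ to (3) and let $t\downarrow0$. This gives $R_s\Gamma(w)\le5/(2s^2)$, so $\sqrt{\Gamma(R_s^2k)}\le2b/s$. The identity $R_s=s^{-2}\int_0^s2rR_r^2\,dr$ now gives $(G)$. ∎

### 2.2 Reduction to bounded data

Both hypotheses are preserved, with the same constants, when $A$ is replaced by $A+\varepsilon$. For $(BE_b)$ this is immediate. For $(G)$ it follows from
$$(1+s^2\varepsilon+s^2A)^{-1}=(1+s^2\varepsilon)^{-1}R_{s/\sqrt{1+s^2\varepsilon}}.$$

It suffices to prove $(R_p)$ for $A+\varepsilon$, uniformly in $\varepsilon$. Indeed, $f_\varepsilon=(A+\varepsilon)^{-1/2}A^{1/2}f$ satisfies $\mathcal E(f-f_\varepsilon)\to0$, and Fatou's lemma applies.

So, **until the end of Section 5, we assume $(G)$ and $P_t1\le e^{-\kappa t}$ for some $\kappa>0$.** In Theorem B this means $A=-\Delta+\kappa$ with $\kappa>0$. No constant in the conclusions will depend on $\kappa$. On $L^\infty$ we then have
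$$\|R_s\|\le(1+\kappa s^2)^{-1},\qquad\|A^{-1/2}\|\le\kappa^{-1/2},\qquad\text{where } A^{-1/2}=\frac1{\sqrt\pi}\int_0^\infty P_r\frac{dr}{\sqrt r}.\tag{4}$$

For $f\in\mathcal F$ we write $g=A^{1/2}f$ and $v=\sqrt{\Gamma(f)}$, so that $\|v\|_2\le\|g\|_2$. Call $f$ *normalized* if $\|g\|_\infty\le\frac12$ and $v\in L^\infty$. The case $p=2$ is trivial, so fix $p>2$ and put $q=2p$.

**Lemma 2.** *Let $N\ge1$. If every normalized $f$ satisfies*
$$\|v\|_q^q\le N^q\|g\|_2^2,\tag{5}$$
*then $(R_p)$ holds with constant $30N$.*

*Proof.* Let $Tg=\sqrt{\Gamma(A^{-1/2}g)}$, a sublinear contraction on $L^2$. If $g\in L^2$ and $|g|\le\frac12$, then $R_sA^{-1/2}g$ is normalized, by $(G)$ and (4). Letting $s\to0$ gives $\|Tg\|_q^q\le N^q\|g\|_2^2$. By homogeneity, $\|Tg\|_q\le2Na\,m(D)^{1/q}$ whenever $|g|\le a1_D$.

Now let $g\in L^2\cap L^p$ and $g_\lambda=g1_{\{|g|\le\lambda\}}$. Splitting $g_\lambda$ into dyadic level sets gives
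$$\|Tg_\lambda\|_q\le2N\sum_{i\ge0}2^{-i}\lambda\;m\{|g|>2^{-i-1}\lambda\}^{1/q}.$$
Put $L=10N$. Minkowski's inequality and $\sum_i2^{-i}2^{(i+1)/2}<5$ give
$$\int_0^\infty\|Tg_\lambda\|_q^q\,\lambda^{p-q-1}d\lambda\le L^q\|g\|_p^p/p .$$
By sublinearity,
$$\int(Tg-L\lambda)_+^2\le2\int_{\{|g|>\lambda\}}g^2+2(L\lambda)^{2-q}\|Tg_\lambda\|_q^q .$$
Integrate this against $(p-2)\lambda^{p-3}d\lambda$, using
$$\int_0^\infty(a-\lambda)_+^2\,(p-2)\lambda^{p-3}d\lambda=\frac{2a^p}{p(p-1)}.\tag{6}$$
The result is $\frac{2L^{2-p}}{p(p-1)}\|Tg\|_p^p\le4L^2\|g\|_p^p$. Since $(2p^2)^{1/p}\le3$, the lemma follows. ∎

For normalized $f$, put $J(\lambda)=\int_{\{v>\lambda\}}(v/\lambda)^4$.

**Lemma 3.** *Let $a,\lambda_0\ge1$. Suppose that for all $\lambda\ge\lambda_0$,*
$$m\{v>a\lambda\}\le\frac{q-4}{2q\,a^q}J(\lambda)+C2^{-\lambda/16}\|g\|_2^2 .$$
*Then (5) holds with $N$ depending only on $q,a,\lambda_0$.*

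*Proof.* For $\lambda<\lambda_0$ use $m\{v>a\lambda\}\le\|g\|_2^2/\lambda^2$. Integrate against $q\lambda^{q-1}d\lambda$. Since $\int_0^\infty q\lambda^{q-1}J(\lambda)\,d\lambda=\frac q{q-4}\|v\|_q^q$, we get
$$a^{-q}\|v\|_q^q\le\tfrac12a^{-q}\|v\|_q^q+C(q,\lambda_0)\|g\|_2^2 .$$
The first term on the right is finite, because $v\in L^2\cap L^\infty$, so it can be absorbed. ∎

### 2.3 The splitting

For normalized $f$, put
$$f_s=R_sf,\qquad u_s=f-f_s=s^2Af_s .$$
Then
$$\|A^{1/2}u_s\|_\infty\le1,\qquad\|u_s\|_\infty\le s.\tag{7}$$
The first bound holds because $A^{1/2}u_s=g-R_sg$. For the second, (4) gives
$$f-P_tf=\frac1{\sqrt\pi}\int_0^\infty\big(r^{-1/2}-(r-t)^{-1/2}1_{r>t}\big)P_rg\,dr .$$
Hence $\|f-P_tf\|_\infty\le4\sqrt{t/\pi}\,\|g\|_\infty$. Averaging over $t=rs^2$ with weight $e^{-r}dr$ gives $\|u_s\|_\infty\le2s\|g\|_\infty\le s$.

## 3. A Caccioppoli inequality and multiscale cutoffs

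This section uses neither curvature nor a chain rule. Write
$$[\chi]_s^2=\|\chi\|_2^2+s^2\mathcal E(\chi).$$

**Lemma 4.** *For $u,w\in\mathcal F_b$,*
$$\|A^{1/2}(uw)-uA^{1/2}w-wA^{1/2}u\|_1\le2\|A^{1/4}u\|_2\|A^{1/4}w\|_2,\tag{8}$$
$$\|A^{1/2}(uw)\|_1\le2\|u\|_2\,\mathcal E(w)^{1/2}+2\|w\|_2\,\mathcal E(u)^{1/2}.\tag{9}$$

*Proof.* By subordination, $Q_r=e^{-rA^{1/2}}$ is an average of the $P_t$. Consider the symmetric bilinear expression
$$D_r(u,w)=u(I-Q_r)w+w(I-Q_r)u-(I-Q_r)(uw).$$
By Jensen's inequality, $D_r(u,u)=Q_r(u^2)-2uQ_ru+u^2\ge0$. Also
$$\int D_r(u,u)\le2\langle u,(I-Q_r)u\rangle\le2r\|A^{1/4}u\|_2^2 .$$
Cauchy–Schwarz gives $\|D_r(u,w)\|_1\le2r\|A^{1/4}u\|_2\|A^{1/4}w\|_2$. Since $u,w,uw\in\mathcal F_b$, the quotient $-D_r(u,w)/r$ converges in $L^2$ to the function in (8). Fatou's lemma proves (8).

Inequality (9) follows from (8), the bound $\|A^{1/4}u\|_2^2\le\|u\|_2\,\mathcal E(u)^{1/2}$, and the arithmetic–geometric mean inequality. ∎

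**Lemma 5 (Caccioppoli inequality).** *Let $u\in\mathcal F$ satisfy $|u|\le s$ and $|A^{1/2}u|\le1$. Then for every $\chi\in\mathcal F_b$,*
$$\int\chi^2\,\Gamma(u)\le16\,[\chi]_s^2 .$$

*Proof.* Put $z=\chi u$. We have the algebraic identity
$$(z(y)-z(x))^2=(u(y)-u(x))\big((\chi z)(y)-(\chi z)(x)\big)+u(x)u(y)(\chi(y)-\chi(x))^2 .$$
Together with $z^2=u\cdot\chi z$ and (1), it gives $\mathcal E(z)\le\mathcal E(u,\chi z)+s^2\mathcal E(\chi)$. By (9),
$$\mathcal E(u,\chi z)\le\|A^{1/2}(\chi z)\|_1\le2\|\chi\|_2\,\mathcal E(z)^{1/2}+2s\|\chi\|_2\,\mathcal E(\chi)^{1/2}.$$
Thus $\mathcal E(z)\le2[\chi]_s\mathcal E(z)^{1/2}+2[\chi]_s^2$, and so $\mathcal E(z)^{1/2}\le3[\chi]_s$.

Finally,
$$\chi(x)(u(y)-u(x))=z(y)-z(x)-u(y)(\chi(y)-\chi(x)).$$
Hence $|\chi|\sqrt{\Gamma(u)}\le\sqrt{\Gamma(z)}+s\sqrt{\Gamma(\chi)}$, and the right side has $L^2$ norm at most $4[\chi]_s$. ∎

**Lemma 6 (cutoffs).** *Let $\varphi_s\in\mathcal F$, $s\in\mathbb D$, satisfy $0\le\varphi_s\le1$, with $\varphi_s=0$ for all large $s$. Put*
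$$O=\{\sup_s\varphi_s>0\},\qquad S=\sum_ss^2\mathcal E(\varphi_s),$$
*and assume $m(O)+S<\infty$. Then there are $\chi_s\in\mathcal F$ with $0\le\chi_s\le1$ such that:*

1. *at each point of $O$ some $\chi_s$ equals $1$, and $\sum_s\chi_s^2\le3\cdot1_O$;*
2. *$\sum_ss^2\mathcal E(\chi_s)\le384\,S$;*
3. *$\varphi_s<1$ on $\{\chi_s>0\}$.*

*Proof.* The function $\delta=\sup_ss\varphi_s$ is bounded, and it is positive exactly on $O$. It plays the role of the distance to $X\setminus O$.

Let $\psi$ vanish outside $(\frac18,1)$, equal $1$ on $[\frac14,\frac12]$, and interpolate linearly in between. Put $\chi_s=\psi(\delta/s)$. Property 1 is clear. If $\chi_s>0$, then $s\varphi_s\le\delta<s$, which is property 3.

The function $\psi$ is $8$-Lipschitz, and at each point at most three of the $\chi_s$ are nonzero. Therefore
$$\sum_ss^2(\chi_s(x)-\chi_s(y))^2\le6\cdot64\,(\delta(x)-\delta(y))^2\le384\sum_ss^2(\varphi_s(x)-\varphi_s(y))^2 .$$
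Likewise $\sum s^2\chi_s^2\le384\sum s^2\varphi_s^2$. The contraction principle gives property 2. ∎

For normalized $f$, combining (7) with Lemmas 5 and 6 gives
$$\sum_s\int\chi_s^2\,\Gamma(u_s)\le C\,(m(O)+S).\tag{10}$$
From now on, $\phi(r)=\min\{(r-1)_+,1\}$.

## 4. Proof of Theorem A

Let $f$ be normalized and let $\lambda,K>0$. Put
$$h=\frac{(v^2-\lambda^2)_+}{\lambda K+K^2/2}\in L^1\cap L^\infty,\qquad\varphi_s=\phi(R_sh).$$
By (4), $\varphi_s=0$ for large $s$. By (2), $m(O)+S\le C\|h\|_2^2$. Take the cutoffs $\chi_s$ of Lemma 6.

Outside $O$ we have $R_sh\le1$ for all $s$. Since $R_sh\to h$ in $L^2$ as $s\to0$, we get $h\le1$, and hence $v\le\lambda+K$, almost everywhere outside $O$.

On $\{\chi_s=1\}$ we have $R_sh<2$. There, Lemma 1 gives
$$\Gamma(f_s)\le b^2R_s(v^2)\le b^2\big(\lambda^2+2(\lambda K+K^2/2)\big)=b^2(\lambda+K)^2 ,$$
so $v\le b(\lambda+K)+\sqrt{\Gamma(u_s)}$. By (10), there is an absolute constant $C_1\ge1$ such that
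$$\int\big(v-b(\lambda+K)\big)_+^2\le C_1\|h\|_2^2.\tag{11}$$

**General $b$.** Take $K=\lambda$. Then (11) gives $m\{v>3b\lambda\}\le C_1\lambda^{-2}J(\lambda)$. Lemma 3 applies with $a=3b$ and $\lambda_0$ depending only on $q$ and $b$. Lemma 2 then gives $(R_p)$.

**The case $b=1$.** Fix $K$ by $K^2=112\,e^2C_1$. Put $V=v/K$ and $\lambda=K\tau$, with $\tau\ge1$. With $r=(V-\tau)_+$ we have
$$h=\frac{r(2\tau+r)}{\tau+1/2}\le2r+r^2 .$$
So (11) gives
$$K^2\,m\{V>\tau+2\}\le C_1\int(2r+r^2)^2 .$$
Let $I=\int_{\{V>1\}}e^V$, which is finite because $V\in L^2\cap L^\infty$. Multiply the last inequality by $e^\tau$ and integrate over $\tau\ge1$. Since $\int_0^\infty e^{-r}(2r+r^2)^2dr=56$, we obtain
$$e^{-2}I-e\,m\{V>1\}\le\int(e^{V-2}-e)_+\le\frac{56C_1}{K^2}I=\tfrac12e^{-2}I .$$
Hence $I\le2e^3m\{V>1\}\le2e^3\|V\|_2^2$.

Now $V^q\le V^2+q^qe^V1_{\{V>1\}}$. So (5) holds with $N=Cq$, and Lemma 2 gives $(R_p)$ with constant $Cp$. ∎

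## 5. Proof of Theorem B

In this section $\mathcal E(u,w)=\int(\nabla u\cdot\nabla w+\kappa uw)$, and we may use the chain rule. Let $f$ be normalized.

We no longer have a pointwise bound for $\nabla f_s$ in terms of averages of $v^2$. Instead we apply $(G)$ to bounded periodic functions of $f_s$. This produces an error term controlled by
$$Z_s=R_s\Gamma(u_s).$$
By $(G)$ we have $\sqrt{\Gamma(u_s)}\le\|v\|_\infty+B\|f\|_\infty/s$. So $\Gamma(u_s)$ and $Z_s$ lie in $L^1\cap L^\infty$. By (4), $\|Z_s\|_\infty\to0$ as $s\to\infty$.

**Lemma 7.** *For $\Lambda\ge1$,*
$$\sum_s\big[(Z_s-\Lambda)_+\big]_s^2\le C\,2^{-\Lambda/32}\|g\|_2^2 .$$

*Proof.* Fix $s$, and write $u=u_s$, $Z=Z_s$ and $Y_\Lambda=(Z-\Lambda)_+$. By the definition of $Z$,
$$\int Z\chi+s^2\mathcal E(Z,\chi)=\int\chi\,\Gamma(u)\qquad(\chi\in\mathcal F).\tag{12}$$

Take $\chi=Y_\Lambda^2$. The left side equals
$$(1+\kappa s^2)\int ZY_\Lambda^2+2s^2\int Y_\Lambda|\nabla Z|^2,$$
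which is at least $32[Y_{\Lambda+32}]_s^2$. By Lemma 5, the right side is at most $16[Y_\Lambda]_s^2$. So $[Y_{\Lambda+32}]_s^2\le\frac12[Y_\Lambda]_s^2$. Since $[Y_\Lambda]_s$ is nonincreasing in $\Lambda$, it remains to treat $\Lambda=1$.

Put
$$\beta^2=\beta_s^2=s^{-2}\|u\|_2^2+s^{-1}\|A^{1/4}u\|_2^2 .$$
We have $u=s^2A^{1/2}R_sg$, and
$$\sup_{\xi>0}\sum_s\frac{(s\xi)^2+(s\xi)^3}{(1+s^2\xi^2)^2}<\infty .$$
So the spectral theorem gives $\sum_s\beta_s^2\le C\|g\|_2^2$. It therefore suffices to show that $[Y_1]_s\le6\beta$.

Let $0\le\chi\in\mathcal F_b\cap L^1$. By (7), (8) and $\|A^{1/4}\chi\|_2^2\le[\chi]_s^2/(2s)$,
$$\mathcal E(u,\chi u)\le\|A^{1/2}(\chi u)\|_1\le\int\chi+3\beta[\chi]_s.\tag{13}$$
Taking $\chi=u^2$ and using the chain rule gives
$$\tfrac34\mathcal E(u^2)\le\mathcal E(u,u^3)\le4s^2\beta^2+3s\beta\,\mathcal E(u^2)^{1/2}.$$
Hence $\mathcal E(u^2)^{1/2}\le6s\beta$. For general $\chi$ as above, the product rule and (13) now give
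$$\int\chi\,\Gamma(u)\le\mathcal E(u,\chi u)-\tfrac12\mathcal E(u^2,\chi)\le\int\chi+6\beta[\chi]_s .$$
Finally, take $\chi=Y_1$. The left side of (12) is then at least $\int Y_1+[Y_1]_s^2$. So $[Y_1]_s\le6\beta$. ∎

### Step 1: choice of cutoffs

Let $n\ge1$ be an integer and let $\lambda\ge8^n$. Put $h=(v^2/\lambda^2-1)_+$. Both $\|h\|_1$ and $\|h\|_2^2$ are at most $J=J(\lambda)$.

The functions $r\mapsto\eta\,\phi(r/\eta)$, $\eta\in\mathbb D$, are nonnegative and nondecreasing, and their sum is $r$ for $r\ge0$. By the contraction principle and (2),
$$\sum_{\eta\in\mathbb D}\eta^2\sum_ss^2\mathcal E\big(\phi(R_sh/\eta)\big)\le CJ .$$
So we can fix $\eta\in\{2^{-n-1},\dots,2^{-2n}\}$ whose term in the outer sum is at most $CJ/n$. Put $\Lambda=\eta\lambda^2$, so that $\Lambda\ge2\lambda$. Define
$$\varphi_s=\max\{\phi(R_sh/\eta),\ \phi(Z_s/\Lambda)\}.$$
These functions vanish for large $s$.

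Let $Y=(Z_s-\Lambda+1)_+$. Then $m\{Z_s>\Lambda\}\le\|Y\|_2^2$, and $\mathcal E(\phi(Z_s/\Lambda))\le\mathcal E(Y)$ by contraction. Put $W=2^{-\lambda/16}\|g\|_2^2$. Lemma 7 and (2) give
$$m(O)\le C(\eta^{-2}J+W),\qquad S\le C(\eta^{-2}J/n+W).\tag{14}$$

Take the cutoffs $\chi_s$ of Lemma 6. As in Section 4, outside $O$ we have $h\le\eta\le1$, so $v\le\sqrt2\,\lambda$ there. Moreover,
$$R_sh<2\eta\quad\text{and}\quad Z_s<2\eta\lambda^2\qquad\text{on }\{\chi_s>0\}.\tag{15}$$

### Step 2: periodic functions of $f_s$

Fix $s$ and put $\sigma=\lambda s$. Let $\theta$ be one of
$$\theta_1(r)=\sigma\sin(r/\sigma),\qquad\theta_2(r)=\sigma(1-\cos(r/\sigma)).$$
Then $\theta(0)=0$, $|\theta|\le2\sigma$, $|\theta'|\le1$ and $|\theta''|\le1/\sigma$. Also $|\theta_1'|+|\theta_2'|\ge1$.

Testing against $\mathcal F_b$ and using the chain rule, we find
$$A\theta(f_s)=\theta'(f_s)Af_s-\theta''(f_s)|\nabla f_s|^2+\kappa\big(\theta(f_s)-f_s\theta'(f_s)\big).$$
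The right side lies in $L^2\cap L^\infty$. Hence $\theta(f_s)\in D(A)$, and $\theta(f_s)=R_sk$ with $k=(1+s^2A)\theta(f_s)\in L^2\cap L^\infty$.

To bound $k$, put $H=h+\lambda^{-2}\Gamma(u_s)$ and use the following:

- $s^2|Af_s|=|u_s|\le s$, by (7);
- $2\kappa s^2|f_s|\le s^2\sqrt\kappa/(1+\kappa s^2)\le s/2$, by (4);
- $|\nabla f_s|^2\le2v^2+2\Gamma(u_s)\le2\lambda^2(1+H)$.

Since $s\le\sigma$, these give $|k|\le6\sigma+2\sigma H$.

Let $k'$ be the truncation of $k$ to $[-6\sigma,6\sigma]$. Put $k''=k-k'$ and $w=R_sk''$, so that $|k''|\le2\sigma H$. Applying $(G)$ to $k'$ gives
$$|\nabla\theta(f_s)|\le6B\lambda+|\nabla w|.\tag{16}$$
By (15), $|w|\le2\sigma R_sH\le8\eta\sigma$ on $\{\chi_s>0\}$.

Test the equation $(1+s^2A)w=k''$ with $\chi_s^2w$ and apply Young's inequality. This gives
$$s^2\int\chi_s^2|\nabla w|^2\le2\int\chi_s^2|w||k''|+4s^2\int w^2|\nabla\chi_s|^2 .$$
Since $\nabla\chi_s=0$ almost everywhere on $\{\chi_s=0\}$, we conclude that
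$$\int\chi_s^2|\nabla w|^2\le32\,\eta\lambda^2\int\chi_s^2H+256\,\eta^2\lambda^2s^2\mathcal E(\chi_s).\tag{17}$$

### Step 3: summation

Write $w_{s,i}$ for the function $w$ associated with $s$ and $\theta_i$. By (16), for every $s$,
$$v\le12B\lambda+|\nabla w_{s,1}|+|\nabla w_{s,2}|+|\nabla u_s| .$$
The sets $\{\chi_s=1\}$ cover $O$, and $v\le12B\lambda$ outside $O$. Therefore
$$(v-12B\lambda)_+^2\le3\sum_s\chi_s^2\big(|\nabla w_{s,1}|^2+|\nabla w_{s,2}|^2+\Gamma(u_s)\big).$$
Integrate, and use (17), (10) and Lemma 6:
$$\lambda^2m\{v>13B\lambda\}\le C\big(m(O)+S+\eta\lambda^2\|h\|_1+\eta^2\lambda^2S\big).$$
Insert (14). Since $\eta\le1/n$ and $(\eta\lambda)^{-2}\le4^{-n}\le1/n$, we obtain
$$m\{v>13B\lambda\}\le\frac CnJ(\lambda)+C2^{-\lambda/16}\|g\|_2^2\qquad(\lambda\ge8^n).$$
Choose $n$ large, depending only on $q$ and $B$. Then Lemma 3 applies with $a=13B$ and $\lambda_0=8^n$. Lemma 2 gives $(R_p)$. ∎

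## 6. Proof of Proposition C

We return to the original semigroup, which now has no killing. The case $p=2$ is trivial. Let $p>2$, $f\in\mathcal F$, $g=A^{1/2}f$ and $v=\sqrt{\Gamma(f)}$. Put
$$\Psi(\lambda)=\int(|g|-\lambda)_+^2 .$$

Fix $\lambda>0$. Let $\pi_n(r)$ be the truncation of $nr$ to $[-\lambda,\lambda]$. The map
$$u\mapsto(A^{1/2}+n+1/n)^{-1}\big(g+nu-\pi_n(u)\big)$$
is a strict contraction of $L^2$. Its fixed point $u\in\mathcal F$ solves
$$A^{1/2}u+u/n+\mu=g,\qquad\mu=\pi_n(u).\tag{18}$$
Below, $o(1)$ refers to $n\to\infty$.

By (1) and subordination, $\langle A^{1/2}u,\zeta(u)\rangle\ge0$ for every nondecreasing Lipschitz function $\zeta$ with $\zeta(0)=0$. We pair (18) with three functions.

- Pairing with $A^{1/2}u$ gives $\mathcal E(u)\le\mathcal E(f,u)$. In particular, $\mathcal E(u)\le\mathcal E(f)$.
- Pairing with $u$ gives $\|u\|_2^2/n\le\langle f,A^{1/2}u\rangle\le\|f\|_2\,\mathcal E(f)^{1/2}$. So $\|u/n\|_2=o(1)$.
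- Pairing with $\operatorname{sign}(\mu)(|\mu|-\tau)_+$, for $0\le\tau<\lambda$, gives $\int(|\mu|-\tau)_+^2\le\int(|\mu|-\tau)_+(|g|-\tau)_+$. Hence $\int(|\mu|-\tau)_+^2\le\Psi(\tau)$.

The last bound shows that $\|\mu\|_2\le\|g\|_2$. It also shows that $D=\{|\mu|=\lambda\}$ satisfies $m(D)\le\Psi(\tau)/(\lambda-\tau)^2$.

Write $u=u'+\mu/n$. Both summands are $1$-Lipschitz functions of $u$ that vanish at $0$, so their energies are at most $\mathcal E(u)$. Since $\mu/n\to0$ in $L^2$ with bounded energy, $\mathcal E(f,\mu/n)=o(1)$.

The function $u'$ vanishes outside $D$. So in formula (1) for $\mathcal E_t(f,u')$, only pairs with $x\in D$ or $y\in D$ contribute. Also $t^{-1}\int f^2(1-P_t1)\to0$, because there is no killing. Symmetry and Cauchy–Schwarz therefore give
$$\mathcal E(f,u')\le\Big(2\int_Dv^2\Big)^{1/2}\mathcal E(u)^{1/2}.$$
Combined with $\mathcal E(u)\le\mathcal E(f,u)$, this yields $\mathcal E(u)\le2\int_Dv^2+o(1)$. Since $|\mu|\le\lambda$, equation (18) gives
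$$\Psi(\lambda)\le\|g-\mu\|_2^2=\mathcal E(u)+o(1)\le2\int_Dv^2+o(1).$$

Take $\tau=(1-1/p)\lambda$ and $a=\lambda/(4p)$. Use $\int_Dv^2\le\int(v^2-a^2)_++a^2m(D)$, and let $n\to\infty$:
$$\Psi(\lambda)\le2\int\Big(v^2-\frac{\lambda^2}{16p^2}\Big)_++\frac18\Psi\big((1-1/p)\lambda\big).$$
Integrate against $(p-2)\lambda^{p-3}d\lambda$ over a bounded interval $(0,\ell)$. The last term can be absorbed, because $\Psi$ is bounded and $(1-1/p)^{2-p}/8\le e/8<\frac12$. Letting $\ell\to\infty$ and using (6),
$$\frac{2\|g\|_p^p}{p(p-1)}\le\frac8p(4p)^{p-2}\|v\|_p^p .$$
Hence $\|g\|_p\le4p\|v\|_p$. ∎
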